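\documentclass[11pt]{article}
\title{On Gromov's Critical Rate of Decay and Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\MC}{\mathcal M}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\dV}{\,d\widehat V}
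\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\begin{document}
\maketitle
\begin{abstract}
We prove that a complete noncompact manifold of dimension $n\ge3$ with
$\Scal>0$ and
\[
\liminf_{x\to\infty}d(p,x)^2\Scal(x)>\frac{n-1}{n}
\]
carries a complete metric with $\Scal\ge1$ and finite volume. This
establishes the supercritical half of Gromov's critical rate of decay
conjecture in every dimension, with the optimal constant. At and below the
critical constant, we show that the same conclusion holds unless the volume of
balls grows at least like an explicit power of the radius, and this power is
optimal. In particular, an open manifold admits a complete metric of uniformly
positive scalar curvature if and only if it admits a complete metric of
positive scalar curvature and finite volume. No Ricci curvature or spin
hypothesis is needed.
\end{abstract}

\section{Introduction}\label{intro:section}
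Throughout, $(M^n,g)$ is a complete Riemannian manifold of dimension $n\ge3$
which is connected, noncompact, and has no boundary. We fix $p\in M$ and write
$r=d(p,\cdot)$.

Gromov's estimate $\Vol(B(p,R))\le C_nR^{n-2}$ for $\Ric\ge0$ and $\Scal\ge1$
is now a theorem of Ge \cite{Ge}, Antonelli \cite{Antonelli}, and Kong--Zhu
\cite{KZ}. Qin \cite{Qin} found the optimal exponent when the scalar bound is
weakened to $\Scal\ge c(1+r)^{-\alpha}$, $\alpha\le2$. Behind results of this
kind lies a more basic question, which makes sense without any assumption on
the Ricci curvature: when does a decaying scalar lower bound allow manifolds
that a uniform one does not? Gromov's \emph{critical rate of decay conjecture}
\cite[Section 3.6.1]{Four} predicts a dimensional threshold $c_n$ with two
properties.
\begin{itemize}
\item[(a)] If $M$ has a complete metric with $\Scal>0$, then for every $C<c_n$
it has one for which, in addition, $\Scal\ge C/r^2$ at infinity.
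\item[(b)] If $M$ has a complete metric with $\Scal>0$, and $\Scal\ge C/r^2$ at
infinity for some $C>c_n$, then it has a complete metric with $\Scal\ge1$.
\end{itemize}

For orientable three-manifolds, Balacheff--Gil Moreno de Mora
Sard\`a--Sabourau \cite{BGS} proved (b) for $C>64$, and Chen \cite{Chen}
reached the sharp range $C>2/3$. Both proofs decompose $M$ into a connected sum
of standard pieces. Chen also obtained topological obstructions in dimensions
four and five when $C>(n-1)/n$. No such decomposition is available for
$n\ge4$, and we know of no earlier proof of (b) in these dimensions.

Our first result proves (b) in all dimensions, by constructing the new metric
directly from the old one.

\begin{theorem}[Scalar curvature above the critical rate]\label{intro:decay}
Suppose that $\Scal>0$ on $M$, and that $\Scal\ge C/r^2$ outside a compact set
for some
\[
    C>\frac{n-1}{n}.
\]
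Then $M$ admits a complete metric $\widetilde g$ with
$\Scal_{\widetilde g}\ge1$ and $\Vol(M,\widetilde g)\le1$.
\end{theorem}

The theorem covers every bound $\Scal\ge c(1+r)^{-\alpha}$ with $c>0$ and
$\alpha<2$. It also turns each obstruction to uniformly positive scalar
curvature, however it was proved, into a quadratic decay theorem with the
constant $(n-1)/n$. Examples are the obstructions for arithmetic manifolds in
\cite{BW} and for exotic $\R^4$'s in \cite{CMM}.

We do not address assertion (a). Our second result shows that, in its range,
the curvature decay controls the volume growth from below.

\begin{theorem}[Volume growth at and below the critical rate]\label{intro:volume}
Suppose that $M$ admits no complete metric with $\Scal\ge1$. If $\Scal_g>0$ on
$M$ and $\Scal_g>C/r^2$ outside a compact set, where $0\le C\le(n-1)/n$, then
\begin{equation}\label{intro:exponent}
    \liminf_{R\to\infty}\frac{\Vol(B(p,R))}{R^{1+\beta}}>0,
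    \qquad
    \beta=\frac{n-1}{n}\left(1-\sqrt{1-\frac{nC}{n-1}}\right).
\end{equation}
\end{theorem}

For $C=0$ this is a scalar curvature version of the Calabi--Yau linear volume
growth theorem. Zhu \cite{Zhu} obtained such a version, by minimal
hypersurface methods, for manifolds that are aspherical at infinity. The next
corollary shows that our topological hypothesis is the weakest possible one.

\begin{corollary}\label{intro:equivalence}
The following are equivalent for a connected open manifold $M^n$, $n\ge3$.
\begin{itemize}
\item[(i)] $M$ has a complete metric with $\Scal\ge1$.
\item[(ii)] $M$ has a complete metric with $\Scal>0$ and
$\liminf_{r\to\infty}r^2\Scal>(n-1)/n$.
\item[(iii)] $M$ has a complete metric with $\Scal>0$ and
$\liminf_{R\to\infty}\Vol(B(p,R))/R=0$.
\item[(iv)] $M$ has a complete metric with $\Scal\ge1$ and finite volume.
\end{itemize}
\end{corollary}

Both theorems are proved for an arbitrary radial bound $\Scal>k(r)$, where
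$k:[1,\infty)\to[0,\infty)$ is continuous. Put
\[
    \lambda=\frac{n}{n-1}
\]
and consider the equation
\begin{equation}\label{intro:ode}
    y''+\frac\lambda4\,k\,y=0 .
\end{equation}
If its solutions oscillate, that is, have arbitrarily large zeros, the
conclusion of Theorem \ref{intro:decay} holds (Theorem \ref{decay:main}).
Otherwise there is a \emph{principal solution} $y$, unique up to a positive
factor, which is eventually positive and satisfies $\int^\infty y^{-2}=\infty$
\cite[Section XI.6]{Hartman}. The same conclusion then holds unless
$\Vol(B(p,R))\ge c\int^Ry^{2/\lambda}$ for some $c>0$ and all large $R$
(Theorem \ref{volume:main}).

Here is an outline of the proof. The new metric has the form
\[
    \widetilde g=v^{4/(n-2)}(g+du^2).
\]
We first find $u$ by solving a prescribed mean curvature equation
\[
    \operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=h(x,u)\]
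on all of $M$. For each $z$, the function $h(\cdot,z)$ obeys the inequality
$2|\nabla h|<\Scal+\lambda h^2$ that governs Gromov's $\mu$-bubbles. One can
picture the graph of $u$ as a staircase whose risers approximate cylinders over
$\mu$-bubbles. The bubbles may be singular in high dimensions, but we never
pass to them: the graph itself is smooth. Its Jacobi equation gives
\begin{equation}\label{intro:spectral}
    -4\Delta_{g+du^2}+\Scal_{g+du^2}\ge\eps(x)>0
\end{equation}
in the sense of quadratic forms.

The main point is that neither $\eps$ nor the bound for the mean curvature
depends on the heights of the risers. By the Michael--Simon inequality, the
local Sobolev constants of the graph do not depend on them either. We may
therefore choose $u$ last, growing so fast that all the local constants are
dominated by a small power of $u$. One weighted energy estimate then produces a
conformal factor with $\Scal_{\widetilde g}\ge1$ and
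$v^{4/(n-2)}\ge u^{-2}$. The second inequality gives
$\widetilde g\ge(d\log u)^2$, and hence completeness.

Replacing $g$ by a graph metric and then deforming conformally goes back to
Schoen and Yau's use of Jang's equation \cite{SY}. Graph equations are also
used to stretch a metric, while keeping a weighted scalar curvature bound, in
the recent work \cite{OAI} on Urysohn width. The construction of $\mu$-bubble
functions from a quadratic decay bound appears in \cite{Four,Chen}. We borrow
these ideas, but use no theorem from these papers.

The manifold $\R^2\times T^{n-2}$ shows that both the constant in Theorem
\ref{intro:decay} and the exponent in Theorem \ref{intro:volume} are optimal.
The metrics are given in Section \ref{sharp:section}.
Section \ref{graph:section} collects the facts about graphs that we need.
Section \ref{height:section} constructs the function $u$, and Section
\ref{conf:section} constructs $v$ and states a criterion common to both
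theorems. Sections \ref{decay:section} and \ref{volume:section} verify the
criterion in the oscillatory and the nonoscillatory case.

\section{Sharpness of the constant and the exponents}\label{sharp:section}

The manifold $\R^2\times T^{n-2}$ has no complete metric with $\Scal\ge1$.
Indeed, any complete metric on it contains bands $T^{n-1}\times[0,1]$ whose two
boundary components are arbitrarily far apart, whereas this distance is bounded
in terms of $n$ when $\Scal\ge1$ \cite{GromovMetric,Zeidler}.

\begin{proposition}\label{sharp:model}
Let $k$ be smooth, positive, and strictly decreasing. Suppose that
\eqref{intro:ode} is nonoscillatory, with principal solution $y>0$ on
$[t_0,\infty)$, $t_0>1$. Then $\R^2\times T^{n-2}$ has a complete metric and a
point $p$ such that $\Scal>0$, $\Scal>k(r)$ outside a compact set, and
\[
    \limsup_{R\to\infty}\frac{\Vol(B(p,R))}{\int_{t_0}^Ry^{2/\lambda}}<\infty .
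\]
\end{proposition}

\begin{proof}
Since $y$ is positive and strictly concave on $[t_0,\infty)$, we have $y'>0$
there. The function $\psi=\lambda y/(2y')$ satisfies
$2\psi'=\lambda+k\psi^2$. As $\lambda/2<1$, we can pick $t_*<t_0$ close to
$t_0$ and extend $\psi$ smoothly to $[t_*,\infty)$ so that $\psi'>\lambda/2$
everywhere and $\psi=\tan(t-t_*)$ on an interval $[t_*,t_1]$, $t_1<t_0$. Let
$0\le\chi\le1$ be smooth, zero near $t_*$, and equal to one on $[t_1,\infty)$.
Define $f_1,f_2$ by
\[
    \frac{f_2'}{f_2}=\frac{\chi}{(n-1)\psi},\qquad
    \frac{f_1'}{f_1}+(n-2)\frac{f_2'}{f_2}=\frac1\psi,
\]
with $f_1=\sin(t-t_*)$ and $f_2=1$ near $t_*$. For a flat torus $T^{n-2}$, the
metric $dt^2+f_1^2d\theta^2+f_2^2g_{T^{n-2}}$ is smooth and complete on
$\R^2\times T^{n-2}$, and
\[
    \Scal=\frac{2\psi'-1}{\psi^2}
    -\left[\Bigl(\frac{f_1'}{f_1}\Bigr)^2+(n-2)\Bigl(\frac{f_2'}{f_2}\Bigr)^2\right].
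\]
Both logarithmic derivatives are nonnegative, so the bracket is at most
$\psi^{-2}$. Hence $\Scal\ge2$ for $t\le t_1$. For $t\ge t_1$ the bracket is
$\psi^{-2}/(n-1)$, so $\Scal=(2\psi'-\lambda)/\psi^2>0$. For $t\ge t_0$ this
equals $k(t)$, and the area of the level sets of $t$ is a constant multiple of
$y^{2/\lambda}$.

Finally, use the connected sum construction of \cite{GL} to replace a small
ball by a long capped cylinder of positive scalar curvature, and let $p$ be its
tip. The diffeomorphism type is unchanged. If the cylinder is long enough, then
$r>t$ outside a compact set. This gives $\Scal=k(t)>k(r)$ there, as well as the
volume bound.
\end{proof}

For $k(t)=C/t^2$, equation \eqref{intro:ode} is of Euler type. It oscillates
exactly when $\lambda C>1$. For $\lambda C\le1$ its principal solution is
\begin{equation}\label{sharp:euler}
    y=t^{(1-\sqrt{1-\lambda C})/2},\qquad\text{so that}\qquad y^{2/\lambda}=t^\beta,
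\end{equation}
with $\beta$ as in \eqref{intro:exponent}. Thus Theorem \ref{intro:decay} fails
for $C=(n-1)/n$, and the exponent in Theorem \ref{intro:volume} is attained for
every $0<C\le(n-1)/n$. For $C=0$ it is attained by the product of $T^{n-2}$
with the cigar $dt^2+\tanh^2t\,d\theta^2$.

\section{Preliminaries on graphs}\label{graph:section}

We use $\Delta=\operatorname{div}\nabla$. The following consequence of a
partition of unity will be needed twice: for every continuous $\epsilon_0>0$ on
$M$ there is a smooth $\sigma>0$ with $\sigma+|\nabla\sigma|\le\epsilon_0$.

\subsection{Graph quantities and identities}

For a smooth function $u$ on a Riemannian $n$-manifold, put
\[
    W=\sqrt{1+|\nabla u|^2},\qquad w=\frac1W,\qquad s=\frac{|\nabla u|}{W},
    \qquad \MC u=\operatorname{div}\frac{\nabla u}{W}.
\]
Thus $s^2+w^2=1$. The metric $\widehat g=g+du^2$ is the one induced on the
graph of $u$ by $g+dz^2$. Its operators carry a hat, its scalar curvature is
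$\Scal_{\widehat g}$, and $d\widehat V=W\,dV$. Let $\nu=(\nabla u,-1)/W$ and let
$\II=\nabla\nu$ be the second fundamental form. The mean curvature is
$H=\MC u$. We have the standard identities
\begin{gather}
    \hn u=\partial_z^{\top},\qquad |\hn u|=s,\qquad \hD u=Hw,\qquad
    \hn w=-\II(\hn u),\label{graph:first}\\
    \hD w=-\bigl(|\II|^2+\Ric(\nu,\nu)\bigr)w-\langle\hn H,\partial_z\rangle,
    \label{graph:jacobi}\\
    \Scal_{\widehat g}=\Scal-2\Ric(\nu,\nu)+H^2-|\II|^2.\label{graph:gauss}
\end{gather}
Here $\Ric$ is the Ricci tensor of the product metric. Where $s>0$, the unit
vector $e=\hn u/s$ has horizontal part of length $w$.

Suppose now that
\begin{equation}\label{graph:equation}
    \MC u=h(x,u),\qquad h\text{ smooth},\qquad \partial_zh\ge0 .
\end{equation}
Then
$\langle\hn H,\partial_z\rangle=s^2\partial_zh+w^2\langle\nabla_xh,\nabla u\rangle
\ge-ws|\nabla_xh|$, and \eqref{graph:jacobi} becomes
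\begin{equation}\label{graph:super}
    \hD w\le-\bigl(|\II|^2+\Ric(\nu,\nu)-s|\nabla_xh|\bigr)w .
\end{equation}

The constant $\lambda$ enters through the next lemma. The usual inequality
$|\II|^2\ge H^2/n$ would give only $(n+1)/n$ in its place. We recover the
difference from the gradient of $w$.

\begin{lemma}\label{graph:spectral}
Suppose that $u$ satisfies \eqref{graph:equation}, that $\eps\le\Scal$ is
continuous, and that $2|\nabla_xh|\le\Scal-\eps+\lambda h^2$. Then, for every
compactly supported Lipschitz function $\phi$,
\begin{equation}\label{graph:spectral-bound}
    \int\bigl(4|\hn\phi|^2+\Scal_{\widehat g}\,\phi^2\bigr)\dV\ge\int\eps\phi^2\dV .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{graph:super} by $2\phi^2/w$ and integrate by parts:
\begin{align*}
    \int2\bigl(|\II|^2+\Ric(\nu,\nu)-s|\nabla_xh|\bigr)\phi^2\dV
    &\le\int\bigl(4\phi\langle\hn\phi,\hn\log w\rangle-2\phi^2|\hn\log w|^2\bigr)\dV\\
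    &\le\int\bigl(4|\hn\phi|^2-\phi^2|\hn\log w|^2\bigr)\dV .
\end{align*}
By \eqref{graph:gauss}, the left side of \eqref{graph:spectral-bound} is
therefore at least $\int P\phi^2\dV$, where
\[
    P=\Scal+H^2+|\II|^2+|\hn\log w|^2-2s|\nabla_xh| .
\]
Choose an orthonormal frame of the graph with $e_1=e$, or any frame if $s=0$.
By \eqref{graph:first}, $|\hn\log w|^2\ge s^2w^{-2}\,\II_{11}^2$. The
Cauchy--Schwarz inequality gives
\[
    |\II|^2+|\hn\log w|^2\ge\frac{\II_{11}^2}{w^2}+\sum_{i=2}^n\II_{ii}^2
    \ge\frac{H^2}{w^2+n-1}=\frac{H^2}{n-s^2}.
\]
The function $1+(n-s^2)^{-1}-\lambda s$ vanishes at $s=1$, and its derivative
on $[0,1]$ is at most $2(n-1)^{-2}-\lambda<0$. So it is nonnegative on $[0,1]$.
Since $H=h$, we conclude that
\[
    P\ge\Scal-s\bigl(2|\nabla_xh|-\lambda h^2\bigr)
    \ge\Scal-s(\Scal-\eps)\ge\eps .\qedhere
\]
\end{proof}

\subsection{The gradient estimate and solvability}

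The next two lemmas are standard. We include the proofs, the first by
Korevaar's method \cite{Korevaar}.

\begin{lemma}\label{graph:gradient}
Let $K\subset\operatorname{int}K'$ be compact sets and let $u$ satisfy
\eqref{graph:equation} near $K'$. Then $\sup_K|\nabla u|$ is bounded in terms
of $K$, $K'$, the metric, the oscillation of $u$ on $K'$, and a bound for
$|h|+|\nabla_xh|$ along the graph over $K'$.
\end{lemma}

\begin{proof}
Constants $C,c>0$ will depend only on the listed data. Take a smooth cutoff
$0\le\xi\le1$, supported in $\operatorname{int}K'$ and equal to one on $K$. Put
\[
    D=1+\operatorname{osc}_{K'}u,\qquad
    \varphi=\xi-\frac{u-\min_{K'}u}{2D},\qquad \eta=\exp(T\varphi)-1,
\]
where $T\ge1$ is a constant. Since $\varphi\ge1/2$ on $K$ and $\varphi\le0$
where $\xi=0$, the function $\eta/w$ has a positive maximum over $K'$ at an
interior point. There $\hD\eta\le(\eta/w)\hD w\le C\eta$ by
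\eqref{graph:super}. Since $H$ is bounded, $|\hD\varphi|\le C$. Hence
$T^2|\hn\varphi|^2\le C(T+1)$ at the maximum point. Fix $T$ so large that this
gives $|\hn\varphi|\le1/(4D)$. Pairing with $e$ shows that
$|\hn\varphi|\ge s/(2D)-Cw$. So $s\le1/2+2DCw$, which forces $w\ge c$ at that
point. It follows that $(\exp(T/2)-1)/w\le\exp(T)/c$ on $K$.
\end{proof}

Once $u$ and $\nabla u$ are bounded, the equation is uniformly elliptic, and
all derivatives of $u$ satisfy interior estimates \cite[Chapters 6 and 13]{GT}.

\begin{lemma}\label{graph:closed}
Let $N$ be a closed Riemannian manifold. Let $h$ be smooth on $N\times\R$, with
$\partial_zh\ge0$ and $h(\cdot,-Z)<0<h(\cdot,Z)$ for some $Z>0$. Then
$\MC u=h(x,u)$ has a smooth solution. If $u_-$ is smooth and
$\MC u_->h(x,u_-)$ on $N$, then $u\ge u_-$.
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$ consider $\MC u=\tau h(x,u)+(1-\tau)u$. When $\tau=0$ it is
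solved by $u=0$. The maximum principle gives $|u|\le Z$, so Lemma
\ref{graph:gradient} gives estimates of all orders, uniformly in $\tau$. The
linearized operator is invertible for $\tau<1$. The continuity method yields
solutions for all $\tau<1$, and a subsequential limit solves the equation for
$\tau=1$. At a negative minimum of $u-u_-$ we would have
\[
    h(x,u)=\MC u\ge\MC u_->h(x,u_-)\ge h(x,u),
\]
which is absurd.
\end{proof}

\section{From scalar curvature to graphs of arbitrary height}\label{height:section}

Assume that $\Scal>0$, and fix a continuous function $\eps$ with
$0<2\eps\le\Scal$. A locally Lipschitz function $h$ on an open subset of $M$
will be called \emph{admissible} if
\begin{equation}\label{height:admissible}
    2|\nabla h|\le\Scal-2\eps+\lambda h^2\qquad\text{almost everywhere.}
\end{equation}
Constants are admissible. So are the maximum and the minimum of two admissible
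functions, and so are $\pm\Lambda$ whenever $\Lambda>0$ and $1/\Lambda$ is
$\frac12$-Lipschitz.

An \emph{admissible sequence} consists of continuous functions
$\bar h_1\le\bar h_2\le\cdots$ from $M$ to $[-\infty,+\infty]$ such that each
$\bar h_i$ equals $-\infty$ outside a compact set and is admissible on the open
set where it is finite. Both of our theorems will be reduced to the following
condition.

\medskip
\noindent\textbf{Condition $(*)$.} \emph{There are a function $\eps$ as above,
an admissible sequence $(\bar h_i)$, and a continuous function
$m:[0,\infty)\to[0,\infty)$ such that}
\begin{equation}\label{height:condition}
    \sup_i\bar h_i>m(r)\ \text{ on }M,\qquad
    \liminf_{R\to\infty}\frac{\Vol(B(p,R))}{\int_0^RA}=0,
    \qquad\text{where }A(t)=\exp\int_0^tm .
\end{equation}

\noindent One should think of $m$ and $A$ as the mean curvature and the area of
the cross-sections of a model end.

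\begin{proposition}[Graphs of arbitrary height]\label{height:main}
Assume $(*)$. There is a continuous function $\Lambda\ge2$ on $M$ with the
following property. For every continuous $\Phi:M\to\R$ there is a smooth
function $u\ge\Phi$ such that $|\MC u|\le2\Lambda$ and
\eqref{graph:spectral-bound} holds on $(M,g+du^2)$.
\end{proposition}

Note that $\Lambda$ and $\eps$ do not depend on $\Phi$.

\begin{proof}
\emph{Step 1: a lower barrier and the choice of $\Lambda$.}
Choose an exhaustion of $M$ by compact smooth domains
$D_i\subset\operatorname{int}D_{i+1}$, $i\ge1$, such that $\bar h_i=-\infty$
outside $D_i$. Let $t_i=d(\cdot,D_i)$. Take $\delta_i>0$ so small that $t_i$ is
smooth on $\{0<t_i<3\delta_i\}$ and
$\{t_i\le3\delta_i\}\subset\operatorname{int}D_{i+1}$. Fix
$\chi_i\in C_c^\infty((\delta_i,2\delta_i))$ with values in $[0,1]$ and equal
to one on some interval. For $0\le\theta<1$ define
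\[
    U_{i,\theta}=\int_0^{t_i}\frac{\theta\chi_i(t)}{\sqrt{1-\theta^2\chi_i(t)^2}}\,dt .
\]
This smooth function vanishes near $D_i$ and is constant on
$\{t_i\ge2\delta_i\}$. As $\theta$ varies, that constant takes every value in
$[0,\infty)$. On the other hand,
\[
    |\MC U_{i,\theta}|=\bigl|\operatorname{div}\bigl(\theta\chi_i(t_i)\nabla t_i\bigr)\bigr|
    \le|\chi_i'(t_i)|+\chi_i(t_i)|\Delta t_i|=:\Lambda_i
\]
for every $\theta$. The $\Lambda_i$ are continuous, with disjoint and locally
finite supports. Put $\Lambda_0=\sum_{i\ge1}\Lambda_i$ and define $\Lambda$ by
\[
    \frac1{\Lambda(x)}=\inf_{x'\in M}
    \left(\frac1{2+\Lambda_0(x')+m(r(x'))}+\frac{d(x,x')}2\right).
\]
The infimum is positive because closed balls are compact. Thus $\pm\Lambda$ are
admissible and
\begin{equation}\label{height:Lambda}
    \Lambda\ge2+\Lambda_0+m(r).
\end{equation}
Set
\[
    h_0=-\Lambda,\qquad h_i=\max\{-\Lambda,\min\{\bar h_i,\Lambda\}\}\quad(i\ge1).
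\]
These functions are admissible on $M$ and nondecreasing in $i$, and
$h_i=-\Lambda$ outside $D_i$. The open sets $\{h_i>m(r)\}$ increase and cover
$M$. Hence
\begin{equation}\label{height:eventually}
    \text{on each compact set, } h_i>m(r)\text{ for all large }i.
\end{equation}

So far nothing depends on $\Phi$. Given $\Phi$, choose numbers
$z_0<z_1<\cdots$ with
\[
    z_i>z_{i-1}+2,\qquad z_{i-1}-1\ge\max_{D_{i+1}}\Phi\qquad(i\ge1).
\]
Choose $\theta_i$ so that $\max U_{i,\theta_i}=z_i-z_{i-1}$, and put
$u_-=z_0-1+\sum_iU_{i,\theta_i}$. Then $u_-$ is smooth and is constant near
each $\partial D_i$. It equals $z_0-1$ on $D_1$ and takes values in
$[z_{i-1}-1,z_i-1]$ on $D_{i+1}\setminus D_i$. In particular,
\begin{equation}\label{height:barrier}
    u_-\ge\Phi,\qquad|\MC u_-|\le\Lambda_0 .
\end{equation}

\emph{Step 2: the prescribed mean curvature.}
Let $\kappa_i=\max_{D_{i+1}}\Lambda$ for $i\ge0$, and define
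\[
h^0(x,z)=
\begin{cases}
h_0(x),& z\le z_0-1,\\
\min\bigl\{\max\{h_i(x),\kappa_i(z-z_i)\},\,h_{i+1}(x)\bigr\},&|z-z_i|\le1,\\
h_{i+1}(x),& z_i+1\le z\le z_{i+1}-1 .
\end{cases}
\]
The formulas agree at $z=z_i\pm1$, because $|h_i|,|h_{i+1}|\le\kappa_i$ on
$D_{i+1}$ and $h_i=h_{i+1}$ elsewhere. So $h^0$ is continuous and nondecreasing
in $z$. Moreover, $|h^0|\le\Lambda$ and each $h^0(\cdot,z)$ is admissible. The
bounds for $u_-$ give
\begin{equation}\label{height:on-barrier}
    h^0(x,u_-(x))=-\Lambda(x).
\end{equation}

We claim that there is a smooth function $h$ on $M\times\R$ with
\begin{equation}\label{height:smooth}
    \partial_zh\ge0,\qquad h^0\le h\le h^0+1,\qquad
    2|\nabla_xh|\le\Scal-\eps+\lambda h^2 .
\end{equation}
By \eqref{height:admissible}, $h^0$ is locally Lipschitz in $x$, uniformly in
$z$. It is also bounded, continuous, and monotone in $z$, so it is uniformly
continuous on $K\times\R$ for every compact $K$. Take a locally finite
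partition of unity $(\rho_\alpha)$ with compact supports in coordinate charts.
Mollify $h^0$ in the $\alpha$-th chart and in $z$, and add the supremum of the
absolute error on $\supp\rho_\alpha\times\R$. The resulting function
$h^{(\alpha)}$ is nondecreasing in $z$ and is at least $h^0$ on that set. As
the mollification radius tends to zero, both
\[
    h^{(\alpha)}-h^0\qquad\text{and}\qquad
    \bigl(2|\nabla_xh^{(\alpha)}|-\Scal+2\eps-\lambda(h^0)^2\bigr)_+
\]
tend to zero uniformly there. The function $h=\sum\rho_\alpha h^{(\alpha)}$
satisfies
\[
    \nabla_xh=\sum\rho_\alpha\nabla_xh^{(\alpha)}
    +\sum(h^{(\alpha)}-h^0)\nabla\rho_\alpha ,
\]
so \eqref{height:smooth} holds if each radius is small enough.

By \eqref{height:Lambda} and \eqref{height:barrier}--\eqref{height:smooth},
\begin{equation}\label{height:sub}
    |h|\le2\Lambda,\qquad h(x,u_-)\le-\Lambda_0-1<\MC u_- .
\end{equation}

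\emph{Step 3: solutions on compact sets.}
For $j\ge2$, choose a collar of $\partial D_j$ in $D_j\setminus D_{j-1}$ on
which $u_-$ is constant. Give the double $N_j$ of $D_j$ a smooth metric that
differs from $g$ only inside the doubled collar. Let $\pi:N_j\to D_j$ be a
smooth map which is the natural one outside the doubled collar and sends the
doubled collar into the collar. Pull back $h$ and $u_-$ by $\pi$. The strict
inequality $h(x,u_-)<\MC u_-$ persists, since in the doubled collar its left
side is negative and its right side is zero.

We have $h(\cdot,z)<0$ for $z\le z_0-1$. By \eqref{height:eventually}, we also
have $h(\cdot,z)>0$ on $D_j$ for large $z$. Lemma \ref{graph:closed} applies on
$N_j$. Restricting its solution, we obtain a smooth function $u_j\ge u_-$ on
$D_{j-1}$ with $\MC u_j=h(x,u_j)$.

\emph{Step 4: a local upper bound independent of $j$.}
Fix $r_1>1$ and let $K=\{r\le r_1-1\}$. For $x_0\in K$ and $j$ large, put
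\[
    E=\{x\in B(x_0,1/2):|u_j(x)-u_j(x_0)|<1/2\}.
\]
The graph of $u_j$ has $|H|\le2\Lambda$, and $M\times\R$ is invariant under
vertical translations. By the monotonicity formula for hypersurfaces of bounded
mean curvature \cite[Section 17]{Simon}, there is $c_K>0$, independent of $j$
and $x_0$, such that
\begin{equation}\label{height:area}
    \int_EW\,dV\ge c_K ,
\end{equation}
where $W$ is computed from $u_j$.

By \eqref{height:eventually}, there are $i_0\ge1$ and $\delta\in(0,1]$ such that
$h_{i_0}\ge m(r)+\delta$ on $\{r\le r_1\}$. Since $A\ge1$, the second part of
\eqref{height:condition} provides $R>r_1$ with
\begin{equation}\label{height:eta}
    \eta:=\frac{\Vol(B(p,R))}{\int_{r_1}^RA}<\frac{\delta c_K}{4A(r_1)} .
\end{equation}
Now choose $i\ge i_0$ such that $h_i\ge m(r)$ on $\{r\le R\}$. We claim that
\begin{equation}\label{height:upper}
    u_j<z_{i-1}+2\quad\text{on }K,\qquad
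    \text{whenever }\{r\le R\}\subset\operatorname{int}D_{j-1}.
\end{equation}

Suppose instead that $u_j(x_0)\ge z_{i-1}+2$ for some $x_0\in K$. Put
\[
    \omega=\min\{(u_j-u_j(x_0)+1)_+,\,2\}.
\]
Where $\omega>0$ we have $u_j>z_{i-1}+1$, and hence $h(x,u_j)\ge h_i$. Let
$\chi=1$ on $[0,r_1]$, $\chi(t)=\int_t^RA\big/\int_{r_1}^RA$ on $[r_1,R]$, and
$\chi=0$ on $[R,\infty)$. The function $\xi=\chi(r)/A(r)$ satisfies
\[
    |\nabla\xi|\le m(r)\,\xi+\frac{\mathbf 1_{B(p,R)}}{\int_{r_1}^RA}
    \qquad\text{almost everywhere.}
\]
Testing the equation for $u_j$ against $\xi\omega$ gives
\[
    \int\xi\omega\,h(x,u_j)\,dV+\int_{\{0<\omega<2\}}\xi\frac{|\nabla u_j|^2}{W}\,dV
    \le\int\omega|\nabla\xi|\,dV\le\int\xi\omega\,m(r)\,dV+2\eta .
\]
Therefore
\[
    \int\xi\omega\,(h_i-m(r))\,dV
    +\int_{\{0<\omega<2\}}\xi\frac{|\nabla u_j|^2}{W}\,dV\le2\eta ,
\]
and both integrands are nonnegative. On $E$ we have $1/2<\omega<3/2$,
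$\xi\ge1/A(r_1)$, and $h_i-m(r)\ge\delta$. Since $W\le1+|\nabla u_j|^2/W$, it
follows that
\[
    \int_EW\,dV\le\frac{4A(r_1)\eta}{\delta}.
\]
This contradicts \eqref{height:area} and \eqref{height:eta}, and proves
\eqref{height:upper}.

\emph{Step 5: passage to the limit.}
The functions $u_j$ are locally uniformly bounded from both sides. By Lemma
\ref{graph:gradient} and interior regularity, a subsequence converges smoothly
on compact sets to a solution $u\ge u_-\ge\Phi$ of $\MC u=h(x,u)$ on $M$. The
remaining assertions follow from \eqref{height:sub}, \eqref{height:smooth}, and
Lemma \ref{graph:spectral}.
\end{proof}

\section{Conformal deformation and a common criterion}\label{conf:section}

Put
\[
    a=\frac{4(n-1)}{n-2},\qquad q=\frac{2n}{n-2},\qquad \tau=\frac{n-2}{n^2},
    \qquad L=-a\hD+\Scal_{\widehat g}.
\]
The metric $v^{4/(n-2)}\widehat g$ has scalar curvature $v^{1-q}Lv$ and volume
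form $v^q\,d\widehat V$. We will use the identity
\begin{equation}\label{conf:gap}
    \frac{4a(q-1)}{q^2}=\frac{4(n-1)(n+2)}{n^2}=4+4\tau .
\end{equation}
Because this number exceeds the coefficient $4$ in
\eqref{graph:spectral-bound}, we may test $Lv$ against $v^{q-1}$.

Assume $(*)$, and let $\Lambda$ be given by Proposition \ref{height:main}. We
first fix two more functions on $M$ which serve for all graphs with
$|\MC u|\le2\Lambda$ at once. Norms in this section are taken with respect to
$d\widehat V$.

\begin{lemma}[A uniform weighted Sobolev inequality]\label{conf:sobolev}
There is a smooth function $0<\sigma\le1$ on $M$ such that, for every smooth
$u$ with $|\MC u|\le2\Lambda$ and every compactly supported Lipschitz $\phi$,
\begin{equation}\label{conf:sobolev-bound}
    \|\sigma\phi\|_q^2\le\int\Bigl(\tau|\hn\phi|^2+\frac\eps4\phi^2\Bigr)\dV .
\end{equation}
\end{lemma}

\begin{proof}
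By Nash's theorem, embed $M$ isometrically in some $\R^N$. The graph of $u$ is
then a submanifold of $\R^{N+1}$. The length of its mean curvature vector is at
most $Y=2\Lambda+n|\II_{M\subset\R^N}|$, a continuous function on $M$ which
does not depend on $u$. The Michael--Simon inequality \cite{MS} gives
\[
    \|\phi\|_{n/(n-1)}\le C_n\int\bigl(|\hn\phi|+Y|\phi|\bigr)\dV .
\]
Applying it to $|\phi|^{2(n-1)/(n-2)}$ and using the Cauchy--Schwarz
inequality, we get $\|\phi\|_q^2\le C_n\int(|\hn\phi|^2+Y^2\phi^2)\dV$. Since
$|\hn\sigma|\le|\nabla\sigma|$, it follows that
\[
    \|\sigma\phi\|_q^2\le C_n\int\Bigl(2\sigma^2|\hn\phi|^2
    +\bigl(2|\nabla\sigma|^2+Y^2\sigma^2\bigr)\phi^2\Bigr)\dV .
\]
It suffices to take $\sigma+|\nabla\sigma|$ small enough at each point.
\end{proof}

Next, set
\[
    B_0=\Scal+2|\Ric|+4\Lambda^2,\qquad B=B_0+a(n-2)\Lambda .
\]
If $|\MC u|\le2\Lambda$ and $u\ge1$, then \eqref{graph:gauss} and
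\eqref{graph:first} give
\begin{equation}\label{conf:upper}
    \Scal_{\widehat g}\le B_0,\qquad
    (-a\hD+B_0)\,u^{-(n-2)/2}\le B\,u^{-(n-2)/2}.
\end{equation}

\begin{proposition}[The common criterion]\label{conf:main}
If $(M,g)$ satisfies $(*)$, then $M$ admits a complete metric $\widetilde g$
with $\Scal_{\widetilde g}\ge1$ and $\Vol(M,\widetilde g)\le1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of the graph.}
Let $C_*$ be the dimensional constant in \eqref{conf:parts} below. Choose a
proper continuous function $\Phi\ge1$ so large that
\begin{equation}\label{conf:Phi}
    \frac{C_*}{\Phi^2}\le\frac\eps4,\qquad
    \frac\eps4\,\Phi^{1/2}\ge\sigma^{-n},\qquad
    \Phi^{1/2}\ge\Bigl(\frac4\eps\Bigr)^{q-1}B^q,\qquad
    \int_M\frac{1+2\Lambda}{\Phi}\,dV\le1 .
\end{equation}
This is possible because $\eps,\Lambda,\sigma,B$ are already fixed. Let
$u\ge\Phi$ be given by Proposition \ref{height:main}. Then $u$ is proper, and
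\eqref{conf:Phi} holds with $u$ in place of $\Phi$.

Testing $\MC u\le2\Lambda$ against the compactly supported function
$(u^{-1}-T^{-1})_+$ and letting $T\to\infty$, we find
$\int u^{-2}|\nabla u|^2W^{-1}\,dV\le\int2\Lambda u^{-1}\,dV$. Since
$W\le1+|\nabla u|^2/W$, this gives
\begin{equation}\label{conf:area}
    \int_Mu^{-2}\dV\le1 .
\end{equation}
Put $f=Bu^{-(n-2)/2}$. By \eqref{conf:Phi}, \eqref{conf:area}, and $n\ge3$,
\begin{equation}\label{conf:source}
    \int_M\Bigl(\frac4\eps\Bigr)^{q-1}u^{1/2}f^q\dV\le\int_Mu^{1-n}\dV\le1 .
\end{equation}
We will solve $Lv=f+v^{q-1}$.

\emph{Step 2: monotone iteration.}
Let $\Omega_1\Subset\Omega_2\Subset\cdots$ be smooth bounded domains exhausting
$M$. Since $a>4$, inequality \eqref{graph:spectral-bound} shows that the first
Dirichlet eigenvalue of $L$ on each $\Omega_j$ is positive. So the Dirichlet
problem is solvable and the maximum principle holds. Put $v_0=0$, solve
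\[
    Lv_j=f+v_{j-1}^{q-1}\ \text{ in }\Omega_j,\qquad v_j=0\ \text{ on }\partial\Omega_j,
\]
and extend $v_j$ by zero. The right side is Lipschitz, so
$v_j\in C^2(\overline\Omega_j)$. By induction and the maximum principle,
$0\le v_{j-1}\le v_j$. We claim that $\phi_j=u^{1/4}v_j^{q/2}$ satisfies
\begin{equation}\label{conf:energy}
    \int\Bigl(2\tau|\hn\phi_j|^2+\frac\eps4\phi_j^2\Bigr)\dV\le1 .
\end{equation}
Observe that, by \eqref{conf:Phi}, this inequality implies
\begin{equation}\label{conf:small}
    \int\sigma^{-n}v_j^q\dV\le1 .
\end{equation}

The claim is trivial for $j=0$. Assume it for $j-1$, and write $v=v_j$,
$\phi=\phi_j$, and $X=\frac14\hn\log u$, so that $|X|\le1/u$. Integration by
parts and \eqref{conf:gap} give
\begin{equation}\label{conf:parts}
\begin{aligned}
    -a\int u^{1/2}v^{q-1}\hD v\dV
    &=\int\Bigl((4+4\tau)|\hn\phi-\phi X|^2
    +\frac{4a}{q}\langle\phi X,\hn\phi-\phi X\rangle\Bigr)\dV\\
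    &\ge\int\Bigl((4+3\tau)|\hn\phi|^2-\frac{C_*}{u^2}\phi^2\Bigr)\dV ,
\end{aligned}
\end{equation}
where $C_*$ comes from Young's inequality and depends only on $n$. Together
with \eqref{graph:spectral-bound} and \eqref{conf:Phi}, this yields
\begin{equation}\label{conf:coercive}
    \int u^{1/2}v^{q-1}Lv\dV\ge\int\Bigl(3\tau|\hn\phi|^2+\frac{3\eps}4\phi^2\Bigr)\dV .
\end{equation}
We now estimate the two terms of $Lv$ from above. Note that $(q-2)n/2=q$. Using
$v_{j-1}\le v$, H\"older's inequality, \eqref{conf:small} for $j-1$, and Lemma
\ref{conf:sobolev}, we obtain
\begin{align*}
    \int u^{1/2}v^{q-1}v_{j-1}^{q-1}\dV
    \le\int v_{j-1}^{q-2}\phi^2\dV
    &\le\Bigl(\int\sigma^{-n}v_{j-1}^q\dV\Bigr)^{2/n}\|\sigma\phi\|_q^2\\
    &\le\int\Bigl(\tau|\hn\phi|^2+\frac\eps4\phi^2\Bigr)\dV .
\end{align*}
Also $fv^{q-1}\le\frac\eps4v^q+(4/\eps)^{q-1}f^q$, so \eqref{conf:source} gives
\[
    \int u^{1/2}v^{q-1}f\dV\le\int\frac\eps4\phi^2\dV+1 .
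\]
Inserting the last two estimates into \eqref{conf:coercive} proves
\eqref{conf:energy}.

\emph{Step 3: the limit.}
From now on let $v=\lim_jv_j$. By \eqref{conf:energy} and the Sobolev
embedding, $v\in L_{\mathrm{loc}}^{q^2/2}$. Thus
$v^{q-2}\in L_{\mathrm{loc}}^{nq/4}$, and $nq/4>n/2$. Each $v_j$ satisfies
$Lv_j\le f+v^{q-2}v_j$ in $\Omega_j$, so the local boundedness theorem for
subsolutions \cite[Theorem 4.1]{HL} bounds the $v_j$ locally uniformly.
Elliptic regularity then shows that $v\in C^2(M)$ and
\[
    Lv=f+v^{q-1}.
\]

Put $v_-=u^{-(n-2)/2}$. Since $v\ge0$, \eqref{conf:upper} gives
\[
    (-a\hD+B_0)\,v\ge Lv\ge f\ge(-a\hD+B_0)\,v_- .
\]
Because $u$ is proper, $v_-\to0$ at infinity. If $v_--v$ were positive
somewhere, it would therefore attain a positive maximum. That is incompatible
with the last inequality, as $B_0>0$. Hence $v\ge v_->0$.

The strict inequality $Lv>v^{q-1}$ holds, and $\int v^q\dV\le1$ by
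\eqref{conf:small}. Approximate $v$ in the strong $C^2$ topology by a smooth
function $\widetilde v$ with $v/2\le\widetilde v\le v$ and
$L\widetilde v>\widetilde v^{\,q-1}$. Then
\[
    \widetilde g=\widetilde v^{\,4/(n-2)}(g+du^2)
\]
is a smooth metric with $\Scal_{\widetilde g}>1$ and volume at most one.
Finally,
\[
    \widetilde g\ge2^{-4/(n-2)}u^{-2}(g+du^2)\ge2^{-4/(n-2)}(d\log u)^2 .
\]
So the proper function $\log u$ is Lipschitz with respect to $\widetilde g$,
and $\widetilde g$ is complete.
\end{proof}

\section{Scalar curvature above the critical rate}\label{decay:section}

In this section and the next, $k:[1,\infty)\to[0,\infty)$ is continuous and
\begin{equation}\label{decay:hypothesis}
    \Scal>0\ \text{ on }M,\qquad \Scal>k(r)\ \text{ on }\{r\ge r_0\}
\end{equation}
for some $r_0\ge1$. Fix a continuous function $\eps>0$ such that
\begin{equation}\label{decay:slack}
    3\eps\le\Scal\ \text{ on }M,\qquad 3\eps\le\Scal-k(r)\ \text{ on }\{r\ge r_0\}.
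\end{equation}
On an interval where a solution $y$ of \eqref{intro:ode} does not vanish, the
function $\mu=2y'/(\lambda y)$ satisfies the Riccati equation
\begin{equation}\label{decay:riccati}
    -2\mu'=k+\lambda\mu^2 .
\end{equation}

\begin{theorem}[The oscillatory case]\label{decay:main}
Assume \eqref{decay:hypothesis}. If \eqref{intro:ode} is oscillatory, then $M$
admits a complete metric with $\Scal\ge1$ and volume at most one.
\end{theorem}

\begin{proof}
Take a nontrivial solution $y$, and choose
$r_0\le a_1<b_1<a_2<b_2<\cdots\to\infty$ so that $a_i,b_i$ are consecutive
zeros of $y$. Define
\[
\bar h_i=
\begin{cases}
+\infty,& r\le a_i,\\
\mu(r),& a_i<r<b_i,\\
-\infty,& r\ge b_i.
\end{cases}
\]
These functions are continuous with values in $[-\infty,+\infty]$, and they
increase with $i$. By \eqref{decay:slack} and \eqref{decay:riccati} they form
an admissible sequence.

Since $\sup_i\bar h_i=+\infty$ everywhere, the first part of
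\eqref{height:condition} holds for every $m$. Choose $m$ growing so fast that
$\int_0^RA\ge R\Vol(B(p,R))$ for all positive integers $R$. Then $(*)$ holds,
and Proposition \ref{conf:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:decay}]
Choose $C'$ with $(n-1)/n<C'<C$ and take $k(t)=C'/t^2$. Then
\eqref{decay:hypothesis} holds, and \eqref{intro:ode} oscillates because
$\lambda C'>1$.
\end{proof}

\begin{remark}
By Proposition \ref{sharp:model}, oscillation is also necessary. Among smooth,
positive, strictly decreasing functions $k$, the bound
\eqref{decay:hypothesis} forces the existence of a complete metric with
$\Scal\ge1$ exactly when \eqref{intro:ode} oscillates. For example, a function
which for large $t$ equals
\[
    \frac{n-1}{n\,t^2}\left(1+\frac{b}{(\log t)^2}\right)
\]
has this effect if and only if $b>1$.
\end{remark}

\section{Volume growth at and below the critical rate}\label{volume:section}

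When \eqref{intro:ode} does not oscillate, the admissible sequence can no
longer be made infinite on compact sets. We can still push it slightly above
the mean curvature of the model end of Section \ref{sharp:section}, and this is
what $(*)$ requires.

\begin{theorem}[The nonoscillatory case]\label{volume:main}
Assume \eqref{decay:hypothesis}. Suppose that \eqref{intro:ode} is
nonoscillatory, and take $r_0$ so large that its principal solution $y$ is
positive on $[r_0,\infty)$. If
\begin{equation}\label{volume:hypothesis}
    \liminf_{R\to\infty}\frac{\Vol(B(p,R))}{\int_{r_0}^Ry^{2/\lambda}}=0,
\end{equation}
then $M$ admits a complete metric with $\Scal\ge1$ and volume at most one.
\end{theorem}

\begin{proof}
The function $y$ is positive and concave on $[r_0,\infty)$, so $y'\ge0$ there.
Put $m=2y'/(\lambda y)$ on $[r_0,\infty)$, and extend $m$ as a constant to
$[0,r_0]$. Then $m\ge0$, and $A$ is a constant multiple of $y^{2/\lambda}$ on
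$[r_0,\infty)$. So \eqref{volume:hypothesis} gives the second part of
\eqref{height:condition}.

Let $R_i=r_0+i$. The solution $y_i(t)=y(t)\int_t^{R_i}y^{-2}$ of
\eqref{intro:ode} is positive on $[r_0,R_i)$. On that interval put
\[
    m_i=\frac{2y_i'}{\lambda y_i}=m-\frac{2}{\lambda\,y^2\int_t^{R_i}y^{-2}} .
\]
Extend $m_i$ as a constant to $[0,r_0]$ and by $-\infty$ to $[R_i,\infty)$.
Since $\int^\infty y^{-2}=\infty$, the functions $m_i$ increase pointwise to
$m$.

Choose a smooth function $0<\delta\le1$ on $M$ with
$8\delta+2|\nabla\delta|\le\eps$. Define
\[
    \bar h_i=\max\Bigl\{m_i(r)+\delta,\ -\frac2{R_i+2-r}\Bigr\}
    \quad\text{on }\{r<R_i+2\},
\]
and $\bar h_i=-\infty$ elsewhere. These functions are continuous, increase with
$i$, and are locally Lipschitz where they are finite. The second entry of the
maximum is admissible, because its reciprocal is $\frac12$-Lipschitz.

Where the first entry realizes the maximum, we have $r<R_i$ and
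$m_i(r)+\delta\ge-1$. Hence $m_i(r)\ge-2$ and
$m_i(r)^2\le\bar h_i^2+4\delta$. Using \eqref{decay:riccati},
\eqref{decay:slack}, and $\lambda\le2$, we obtain almost everywhere on this set
\begin{align*}
    2|\nabla\bar h_i|
    &\le\Scal-3\eps+\lambda m_i(r)^2+2|\nabla\delta|\\
    &\le\Scal-3\eps+\lambda\bar h_i^2+8\delta+2|\nabla\delta|
    \le\Scal-2\eps+\lambda\bar h_i^2 .
\end{align*}
So $(\bar h_i)$ is an admissible sequence, and
$\sup_i\bar h_i\ge m(r)+\delta>m(r)$. Thus $(*)$ holds, and Proposition
\ref{conf:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:volume}]
Take $k(t)=C/t^2$. By \eqref{sharp:euler},
$\int_{r_0}^Ry^{2/\lambda}\sim R^{1+\beta}/(1+\beta)$. If the lower limit in
\eqref{intro:exponent} were zero, Theorem \ref{volume:main} would give a
complete metric with $\Scal\ge1$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:equivalence}]
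Clearly (iv) implies (i) and (iii), and (i) implies (ii). Theorem
\ref{intro:decay} shows that (ii) implies (iv). Theorem \ref{volume:main}, with
$k=0$ and $y=1$, shows that (iii) implies (iv).
\end{proof}

\end{document}
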